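# Spherical t-designs on S² with (2/π + o(1))t² points

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c_0>2/\pi$ and all large $t$, the two-sphere carries a spherical $t$-design of every cardinality $N\ge c_0t^2$. This lowers the constant $54$ of Xu and Xu to $2/\pi=0.636\ldots$ and answers their question whether a constant at most $1$ is attainable. In particular, $t$-designs with exactly $(t+1)^2$ points exist for all large $t$. We also show that for every $t\ge1$, every cardinality $N\ge10(t+1)^2$ occurs.

## 1. Introduction

A *spherical $t$-design* is a finite set of distinct points of $S^2$ on which every polynomial of degree at most $t$ has the same average as on the sphere. Let $\mathcal N(t)$ be the least size of such a set.

Delsarte, Goethals and Seidel [DGS] proved $\mathcal N(t)\ge t^2/4$. Bondarenko, Radchenko and Viazovska [BRV] proved that designs of every size $N\ge Ct^2$ exist, for some large constant $C$.

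The best explicit constant I know of is due to Xu and Xu [XX]. They obtain designs with $6q^2$ points for every $q\ge3t$, so $\mathcal N(t)\le54t^2$, and they announce that computer-assisted estimates give $35$. They leave open the case of arbitrary $N\ge54t^2$. They also ask whether $\mathcal N(t)\le C_2t^2$ can be established for all large $t$ with $C_2\le1$.

Chen and Womersley [CW] conjectured that designs with exactly $(t+1)^2$ points always exist. This was verified for $t\le100$ in [CFL]. Hardin and Sloane [HS] conjectured $\mathcal N(t)\le(\frac12+o(1))t^2$. The recent bound $(\frac{13}{32}+o(1))t^2$ of Cheng and Yu [CY] allows unequal weights and does not apply to designs.

We prove the following.

**Theorem 1.** *For every $c_0>2/\pi$ there is $t_0$ such that, for all $t\ge t_0$ and all integers $N\ge c_0t^2$, there is a spherical $t$-design on $S^2$ with exactly $N$ points. In particular,*
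$$\limsup_{t\to\infty}\frac{\mathcal N(t)}{t^2}\le\frac2\pi,$$
*and $t$-designs with exactly $(t+1)^2$ points exist for all sufficiently large $t$.*

The proof uses compactness and gives no value for $t_0$. The Hardin–Sloane conjecture remains open. The next theorem covers all degrees. Since $10(t+1)^2\le40t^2$, it contains the main theorem of [XX] and removes its restriction on $N$.

**Theorem 2.** *For all integers $t\ge1$ and $N\ge10(t+1)^2$ there is a spherical $t$-design on $S^2$ with exactly $N$ points.*

**Method.** We first construct about $t^2/\pi$ points that, near every point of the sphere, resemble either a lattice or a stack of independently shifted rows. They integrate polynomials almost exactly. We then split each point into two, at distance of order $\delta/t$. The splitting creates an error of order $\delta^3$, while the resulting configuration can correct errors of order $\delta^2$.

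The final correction uses the gradient flow and degree argument of [BRV]. The sampling inequality uses Beurling's method of weak limits. That shifting rows preserves a spectral gap is familiar from the stacked-slider configurations of [ZST]. The construction at the poles was suggested by integral affine structures on $S^2$ with focus–focus singularities [KS]. Theorem 2 uses Kane's idea [K] of comparing the maximum of a polynomial on a path with its variation.

**Notation.** Integrals over $S^2$ and norms $\|\cdot\|_1$ refer to area, of total mass $4\pi$, and $d$ is geodesic distance. We write $\Pi_T$ for the real spherical polynomials of degree at most $T$, and $\Pi_T^0$ for those of mean zero. Fourier transforms use $e^{-2\pi i\xi\cdot x}$. The *spectrum* of a function is the support of its Fourier transform.

**Lemma 3** ([BRV]). *Let $y_1,\dots,y_N:\Pi_t^0\to S^2$ be continuous, with $y_1(P),\dots,y_N(P)$ distinct for each $P$. If $\sum_iP(y_i(P))>0$ on the unit sphere of some norm, then there is a $t$-design with $N$ points.*

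*Proof.* Let $G_y\in\Pi_t^0$ represent evaluation at $y$ in the $L^2$ inner product. On the unit sphere, $\sum_iG_{y_i(P)}$ has positive inner product with $P$. By Brouwer's theorem it vanishes for some $P$ in the unit ball. The corresponding points form a design. ∎

In Sections 2–6 we fix
$$0<\lambda<\lambda'<\rho<1,\qquad N=8\pi n^2,$$
where $N$ is a large integer and $n$ is real. We shall construct an $N$-point design of degree $\lfloor2\pi\lambda n\rfloor=\lfloor\lambda\sqrt{\pi N/2}\rfloor$. Choosing $\lambda^2c_0\ge2/\pi$ then proves Theorem 1. Constants $c,C>0$ never depend on $n$ or on the polynomial under consideration.

## 2. Grids on the sphere

**Definition.** A family of finite sets $X_n\subset S^2$ is a *grid* if $S^2$ has a finite open cover, independent of $n$, such that each member $U$ has area-preserving coordinates $(a,b)$ in which
$$X_n\cap U=\{x\in U:\ nb=j\in\mathbb Z,\ \ na+s_j(a)\in\mathbb Z\}.$$
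The smooth functions $s_j$ and the coordinates may depend on $n$. The coordinates must converge in $C^\infty(\overline U)$. Each chart must be of one of the following two types, with the gradient inequalities imposed on the limiting coordinates on $\overline U$.

* **(L)** All $s_j$ vanish, and $|k\nabla a+l\nabla b|>\rho$ for all $(k,l)\in\mathbb Z^2\setminus\{0\}$.
* **(R)** We have $\rho<|\nabla b|<1/\rho$. For each $r\ge1$, the partial sums $\sum_{j\le J}s_j^{(r)}$ are bounded uniformly in $J$ and $n$.

A grid has $O(1)$ points in each cap of radius $1/n$.

**Proposition 4.** *There is a grid $X_n$ with the following property. For any bounded family of integers $k_n$, there is a grid with $|X_n|+k_n$ points that agrees with $X_n$ outside one circle of latitude $\mathcal C_n$. These circles tend to the equator.*

*Proof.* We first construct a planar pattern that is a square lattice near the origin and lies on concentric circles far from it. Let $(r,\varphi)$ be polar coordinates and $Q$ the closed first quadrant. We choose a small $\varepsilon>0$, and afterwards a much smaller $w>0$.

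*Step 1: curves passing from squares to circles.* Choose a smooth function $\beta(r)\in[0,\pi/4]$ that equals $\pi/4$ near $0$, vanishes for $r\ge1/2$, and satisfies $|r\beta'|\le\varepsilon$. For $0\le\varphi\le\pi/4$ consider
$$r\cos\gamma,\qquad \gamma=\max(\beta(r)-\varphi,0),$$
and extend this function to $Q$ by symmetry in $x,y$. It is $C^1$. For $\varphi\le\pi/4$, its gradient in the polar frame is $(\cos\gamma-r\beta'\sin\gamma,\ \sin\gamma)$.

Smooth it by a symmetric, $C^1$-small change. Since $r-x=O(y^2)$ near the positive $x$-axis, a further such change makes it equal to $x$ near $[2,6]\times\{0\}$. We obtain a smooth symmetric function $\psi_0$ on $Q$ and a small $r_0>0$ with these properties:

* $\psi_0=(x+y)/\sqrt2$ for $r\le3r_0$, and $\psi_0=r$ for $r\ge7$.
* $\psi_0(|x|,|y|)$ is smooth for $r>1$, and $\psi_0=x$ near $[2,6]\times\{0\}$.
* $\big||\nabla\psi_0|-1\big|\le2\varepsilon$ and $\partial_r\psi_0>1/2$.
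* $(p(x),q(x)):=\nabla\psi_0(x,0)$ is within $2\varepsilon$ of $(\cos\beta(x),\sin\beta(x))$.

*Step 2: lattice coordinates along the axes.* Let $F$ be smooth and even, with $0\le F'\le1$ on $[0,\infty)$ and $F(s)=|s|$ for $|s|\ge1$. Near the strip $r_0\le x\le5$, $|y|\le3w$, put
$$A(x,y)=\psi_0(x,0)-\Big(\frac1{2p(x)}-q(x)\Big)\,wF(y/w).$$
Since $A_x=p+O(w)$, we can solve for $x=\xi(A,y)$. Define
$$B=\int_0^y\xi_A(A,y')\,dy'.$$
Then $dA\wedge dB=dx\wedge dy$, the function $A$ is even in $y$, and $B$ is odd in $y$. We have $\xi_A=1/p+O(w)$ and $\xi_{AA}=O(1)$. Hence, for $y\ge0$,
$$\nabla B=(0,1/p)+O(w),\qquad \nabla(A+B/2)=(p,s)+O(w),\tag{1}$$
where $s=(1-F'(y/w))/(2p)+F'(y/w)\,q$.

For $w\le y\le3w$, the difference $A+B/2-\psi_0$ is $O(w^2)$ and its gradient is $O(w)$. Use a cutoff in $y/w$ to define $\psi$ equal to $A+B/2$ for $0\le y\le2w$ and to $\psi_0$ for $y\ge3w$. Make the symmetric change along the $y$-axis. Near $x=r_0$ we have $A+B/2=\psi_0$, so setting $\psi=\psi_0$ elsewhere gives a smooth function on $Q\cap\{r<5\}$. It satisfies $\partial_r\psi>0$. At distance at least $w$ from the axes, $\big||\nabla\psi|-1\big|\le2\varepsilon+O(w)$.

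We claim that all nonzero vectors of the lattice generated by the two gradients in (1) have length greater than $\rho$, if $\varepsilon$ and $w$ are small. By continuity it suffices to prove the lower bound $1$ for the vectors $(kp,\ ks+l/p)$ when
$$p=\cos\beta,\qquad \sin\beta\le s\le\frac1{2p},\qquad 0\le\beta\le\frac\pi4 .$$
If $k=0$, the length is at least $1/p\ge1$. If $|k|=1$, it is at least $\sqrt{p^2+s^2}\ge1$. If $|k|\ge2$, it is at least $2p>1$. Reflection in the axis exchanges $A+B/2$ and $A-B/2$, so the claim also holds for $y<0$.

*Step 3: points on the curves.* Let $\Psi$ be either $\psi$, on the levels $0<\ell<9/2$, or $\psi_0$, on the levels $\ell>5/2$. Its level sets in $Q$ are arcs joining the two axes. Let $\chi$ be the integral of $1/|\nabla\Psi|$ with respect to arc length along a level arc, starting at the $x$-axis. Let $T(\ell)$ be the integral over the whole arc. Then $(\chi,\Psi)$ are area-preserving coordinates.

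For $\Psi=\psi$ we have $\chi=B$ in the strip $0\le y<2w$. In the part of this strip with $2<x<5$,
$$B=y,\qquad \psi=x+\tfrac12\big(y-wF(y/w)\big),\tag{2}$$
so $\psi=\psi_0$ there when $y\ge w$. Thus the two choices of $\Psi$ give the same $\chi$ and $T$ on their common levels.

Any sequence of residues modulo $1$ has representatives in $(-1,1)$ whose partial sums stay in $(-1,1)$: choose each with sign opposite to the current sum. Call these representatives *balanced*. The zero residue is represented by $0$.

Choose balanced $\sigma_j\equiv-nT(j/n)\pmod 1$. Fix a smooth function $\eta$ that equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$. Let $Z(\Psi)$ consist of the points of $Q$ with
$$n\Psi=j\in\mathbb Z,\qquad n\chi+\sigma_j\,\eta\big(\chi/T(j/n)\big)\in\mathbb Z,\tag{3}$$
together with their rotations through multiples of $\pi/2$. Include the origin in $Z(\psi)$. Near the two ends of an arc, the second condition reads $n\chi\in\mathbb Z$ and $n(T-\chi)\in\mathbb Z$ respectively. So near each axis the pattern is symmetric under reflection in that axis.

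These patterns have charts of the required types:

* On the levels meeting $r<2r_0$ we have $T(\ell)=2\ell$ and $\sigma_j=0$. In this disc $Z(\psi)$ is the square lattice $n(x\pm y)/\sqrt2\in\mathbb Z$, of type (L).
* In the strip $x>r_0$, $|y|<2w$, the set $Z(\psi)$ is given by $nB\in\mathbb Z$ and $n(A+|B|/2)\in\mathbb Z$. Equivalently, $nB\in\mathbb Z$ and $n(A+B/2)\in\mathbb Z$. This is of type (L) by Step 2. The other three strips are rotations of this one.
* Away from the origin, at distance more than $w$ from the axes, (3) is of type (R) with $(a,b)=(\chi,\Psi)$. The bounds on partial sums follow by Abel summation, because $T$ is smooth and positive.
* Near the axes, $Z(\psi_0)$ is of type (R) with $s_j=0$, where $\chi$ is measured with sign from the axis.

*Step 4: joining the two patterns.* Use $Z(\psi)$ for $r\le3$ and $Z(\psi_0)$ for $r\ge4$. In between, they agree at distance at least $w$ from the axes. In the box $3<x<4$, $|y|<2w$, use the points
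$$ny=j\in\mathbb Z,\qquad nx+\sigma_j'\,\eta(4-x)\in\mathbb Z,$$
where the $\sigma'_j\equiv\frac12\big(|j|-nwF(j/(nw))\big)$ are balanced. By (2), this agrees with $Z(\psi)$ near $x=3$. It agrees with $Z(\psi_0)$ near $x=4$, and with both for $|y|\ge w$. It is of type (R) with $(a,b)=(x,y)$. Treat the other three boxes in the same way.

*Step 5: passing to the sphere.* Let $\theta$ be colatitude. For small fixed $h>0$, map the disc $r<9$ to a polar cap by $2\sin(\theta/2)=hr$, keeping $\varphi$. This multiplies areas by $h^2$ and lengths by $h(1+O(h^2))$. Transfer the planar pattern with parameter $hn$, and multiply its chart coordinates by $h$. Conditions (L) and (R) persist. Do the same at the south pole.

Near the two cap boundaries, the rows are the circles $n\Psi\in\mathbb Z$, where respectively
$$\Psi=2\sin(\theta/2),\qquad \Psi=\lfloor\pi n\rfloor/n-2\cos(\theta/2).$$
Join these by a smooth function $\Psi(\theta)$ with $\Psi'=1+O(h^2)+O(1/n)$ that converges smoothly as $n\to\infty$. Place points on the intermediate circles by (3), again with balanced $\sigma_j$. The new charts are of type (R), and we have a grid.

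Finally, on one quarter of the row nearest the equator, replace $\sigma_j$ by $\sigma_j+k_n$. The result is again a grid, and the number of points changes by $k_n$. ∎

## 3. Grids integrate almost exactly

**Proposition 5.** *For a grid $X_n$, large $n$, and $f\in\Pi_{2\pi\lambda'n}$,*
$$\Big|\sum_{x\in X_n}f(x)-n^2\int f\Big|\le C\big(\|f\|_1+\|\nabla f\|_1\big).$$

*Proof.* We begin with an oscillatory integral estimate. Let $\Lambda\ge n$ and let $\Phi$ be real. Suppose that $g$ and $\nabla\Phi/\Lambda$ are bounded in every $C^r$ norm, and that $|\nabla\Phi|\ge\max(\rho n,c\Lambda)$ on the support of $g$. Then for every $m$,
$$\Big|\int fg\,e^{2\pi i\Phi}\Big|\le C_m\Lambda^{-m}\|f\|_1.\tag{4}$$

To see this, let $f_l$ be the harmonic component of $f$ of degree $l$, and let $E=l(l+1)$. Since $\lambda'<\rho$, we have $4\pi^2|\nabla\Phi|^2-E\ge c\Lambda^2$. Put $h=g/(E-4\pi^2|\nabla\Phi|^2)$. Then
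$$(\Delta+E)(he^{2\pi i\Phi})=\big(g+4\pi i\nabla\Phi\cdot\nabla h+2\pi i\,h\Delta\Phi+\Delta h\big)e^{2\pi i\Phi},$$
and the left side is orthogonal to $f_l$. So in the integral against $f_l$ we may replace $g$ by an amplitude that is $O(1/\Lambda)$ in every $C^r$ norm. Iterate, and sum over the $O(n)$ values of $l$ using $\|f_l\|_1\le(2l+1)\|f\|_1$. This proves (4).

By a partition of unity, it suffices to estimate the quadrature error for $G=gf$, with $g$ supported in one chart.

In type (L), Poisson summation gives
$$\sum_{X_n}G=n^2\sum_{k,l}\int G\,e^{2\pi in(ka+lb)}.$$
Apply (4) with $\Lambda=n(|k|+|l|)$ to the terms with $(k,l)\ne0$.

In type (R), Poisson summation along each row gives
$$\sum_{X_n}G=\sum_{j,k}\int G(a,j/n)\,(n+s_j'(a))\,e^{2\pi ik(na+s_j(a))}\,da.\tag{5}$$
For $k\ne0$, Fourier inversion in $b$ bounds the $(j,k)$ term by
$$\int_{\mathbb R}\Big|\iint G\,(n+s_j')\,e^{2\pi i\Phi}\,da\,db\Big|\,d\omega,\qquad\Phi=k(na+s_j(a))+\omega b.$$
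The component of $\nabla\Phi$ perpendicular to $\nabla b$ has length $|k|(n+s_j')/|\nabla b|\ge\rho n$. So (4) applies with $\Lambda=n|k|+|\omega|$. There are $O(n)$ rows, and these terms total $O(\|f\|_1)$.

The terms of (5) with $k=0$ sum to
$$n^2\sum_l\int G\,e^{2\pi inlb}+\sum_j\int G(a,j/n)\,s_j'(a)\,da.$$
By (4), the first sum is $n^2\int G+O(\|f\|_1)$. By Abel summation in $j$, the second is at most $C\iint|\partial_bG|\le C(\|f\|_1+\|\nabla f\|_1)$ in absolute value. ∎

## 4. Uniqueness in the plane

Let $\mathcal B$ be the space of bounded fields $W:\mathbb R^2\to\mathbb C^2$ with spectrum in the disc $|\xi|\le\lambda'$. In this section $\|\cdot\|$ is the supremum norm. Bernstein's inequality gives $\|\nabla W\|\le C\|W\|$, and it also applies to the restriction of $W$ to any line.

For $\Gamma\subset\mathbb R^2$ and $u\in\mathbb R^2$, put
$$D(W)=\|\operatorname{curl}W\|+\sup_\Gamma\big(|W|+|\partial_uW|\big).$$
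Call $(\Gamma,u)$ *stable* if there is $K$ with $\|W\|\le K\,D(W)$ for all $W\in\mathcal B$.

**Lemma 6 (rows).** *There is $\tau>0$, depending only on $\lambda'$ and $\rho$, such that $(\Gamma,(1,\tau))$ is stable whenever*
$$\Gamma=\{(x_j+ih,\ y_0+j/h):i,j\in\mathbb Z\},\qquad \rho\le h\le1/\rho,$$
*with arbitrary real $x_j$ and $y_0$.*

*Proof.* Let $f$ be bounded on $\mathbb R$ with spectrum in $[-\lambda',\lambda']$. For any two-sided arithmetic progression $Z$ with step in $[\rho,1/\rho]$,
$$\|f\|\le C\sup_Z(|f|+|f'|).\tag{6}$$
Otherwise, translation and a normal families argument give a nonzero entire function of exponential type at most $2\pi\lambda'$, bounded on $\mathbb R$, with double zeros on such a progression. Its zeros would have density at least $2\rho>2\lambda'$, contradicting Jensen's formula.

Take a Schwartz function $k$ on $\mathbb R$ with $\hat k=1$ near $0$ and $\hat k$ supported in $|\xi|<\rho-\lambda'$. Let $W^0$ be the convolution of $W$ with $k$ in the first variable. Put $W^1=W-W^0$, $u=(1,\tau)$ and $D=D(W)$. The constants below do not depend on $\tau\in(0,1)$. By *rows* we mean the full lines $y=y_0+j/h$.

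For $f$ as above, $k(x-\cdot)f$ has spectrum in $(-\rho,\rho)$. By Poisson summation, its integral equals its Riemann sum over $Z$. Hence $W^0$ and $\partial_uW^0$ are $O(D)$ on the rows. By Bernstein's inequality so is $\partial_1W^0$, and therefore $\partial_2W^0=O(D/\tau)$ on the rows. Applying (6) vertically gives $\|W^0\|\le CD/\tau$.

We also have $D(W^1)\le CD$. Put $E=D+\tau\|W^1\|$. Then $W^1$ and $\partial_1W^1$ are $O(E)$ on $\Gamma$. By (6) and Bernstein's inequality, they are $O(E)$ on the rows. The same then holds for $\partial_2W^1_1=\partial_1W^1_2-\operatorname{curl}W^1$. Applying (6) vertically gives $\|W_1^1\|\le CE$, and the curl identity now gives $\|\partial_1W_2^1\|\le CE$.

The spectrum of $W^1$ lies in a fixed compact set disjoint from $\{\xi_1=0\}$. So $W_2^1$ is the convolution of $\partial_1W_2^1$ with a fixed integrable kernel. Thus $\|W^1\|\le C(D+\tau\|W^1\|)$. Choose $\tau<1/(2C)$. ∎

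Now let $L$ be a lattice of covolume $1$ whose nonzero vectors have length greater than $\lambda'$. Call $u$ *good for $L$* if the following holds. Whenever $\xi_1,\dots,\xi_m$ are distinct points of one coset of $L$ in the disc $|\xi|\le\lambda'$, the system
$$\xi_i\times v_i=0\ \ (1\le i\le m),\qquad\sum_iv_i=0,\qquad\sum_i(u\cdot\xi_i)v_i=0\tag{7}$$
has only the zero solution $v_i\in\mathbb C^2$. Here $\times$ denotes the determinant.

**Lemma 7 (lattices).** *Every such $L$ has a good vector, and goodness is an open condition on $(L,u)$. If $u$ is good for $L$ and $\Gamma$ is a translate of the dual lattice $L^*$, then $(\Gamma,u)$ is stable.*

*Proof.* *Openness.* A limit of normalized nonzero solutions of (7) is a nonzero solution.

*Stability.* We may assume $\Gamma=L^*$. If stability fails, translation by periods and a normal families argument give a nonzero $W\in\mathcal B$ with $D(W)=0$. By Poisson summation, the distributions $v_l(\xi)=\widehat W(\xi+l)$, $l\in L$, satisfy (7) with the points $\xi+l$. Near a given $\xi_0$, only those with $|\xi_0+l|\le\lambda'$ can be nonzero. They satisfy a linear system with smooth coefficients that is injective at $\xi_0$, and therefore has a smooth left inverse nearby. So $\widehat W=0$, a contradiction.

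*Existence.* Rescale so that the disc has radius $1$. Then $L$ has minimum distance greater than $1$ and covolume $\omega>1$. Consider all points of one coset that lie in the disc.

No three of them are collinear. There are at most four, because among five, two would be congruent modulo $2L$ and their midpoint would be a third collinear point. None is a convex combination $\xi=\sum\alpha_i\xi_i$ of the others, because
$$\sum\alpha_i|\xi_i-\xi|^2=\sum\alpha_i|\xi_i|^2-|\xi|^2\le1.$$
If there are four, they therefore form a convex quadrilateral in which any three vertices span area $\omega/2$, by Pick's theorem. It is a parallelogram whose sides form a basis of $L$.

We shall choose $u$ orthogonal to no nonzero vector of $L$, so that the numbers $u\cdot\xi_i$ are distinct. Then (7) has no nonzero solution if $m\le2$. If $m=3$, a nonzero solution has all $v_i$ nonzero and proportional. This forces the $\xi_i$ to be collinear, which is impossible.

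It remains to treat a parallelogram
$$\xi_{ij}=(i-x)e+(j-y)f,\qquad i,j\in\{0,1\}.$$
We have $|1-x|\,\omega=|\xi_{10}\times\xi_{11}|\le1$ and $|x|\,\omega=|\xi_{00}\times\xi_{01}|\le1$. So $0<x<1$, and likewise $0<y<1$. We claim that
$$\frac7{16}\le\frac{y(1-y)}{x(1-x)}\le\frac{16}7.\tag{8}$$
By symmetry it suffices to prove the upper bound for $x\le1/2$. If $x\ge1/8$, it follows from $x(1-x)\ge7/64$. If $x<1/8$, then $(\xi_{10}\cdot\xi_{11})^2\le1-(1-x)^2<1/4$. Since $(1-x)e=(1-y)\xi_{10}+y\xi_{11}$ and $|e|>1$,
$$(1-x)^2\le(1-y)^2+y^2+y(1-y)=1-y(1-y).$$
Thus $y(1-y)\le x(2-x)\le\frac{15}7x(1-x)$. This proves (8).

Write $v_{ij}=c_{ij}\xi_{ij}$, and set $S=\sum c_{ij}$ and $T=\sum c_{ij}(i-x)(j-y)$. The second equation of (7) says
$$\sum c_{ij}(i-x)=\sum c_{ij}(j-y)=0.$$
Using $(i-x)^2=(1-2x)(i-x)+x(1-x)$ and its analogue for $j$, the third equation becomes
$$(u\cdot e)\,x(1-x)\,S+(u\cdot f)\,T=0,\qquad (u\cdot f)\,y(1-y)\,S+(u\cdot e)\,T=0.$$
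If $(u\cdot e)^2/(u\cdot f)^2\notin[7/16,16/7]$, then (8) gives $S=T=0$. The four functions $1$, $i-x$, $j-y$, $(i-x)(j-y)$ are independent on $\{0,1\}^2$, so all $c_{ij}$ vanish.

Finally we choose one $u$ for all cosets. If no parallelogram occurs, any $u$ as above works. Otherwise fix one, with signs chosen so that $\gamma=e\cdot f\ge0$. Since $|e+f|\le2$, we have $\gamma<1<\min(|e|^2,|f|^2)$. The identity
$$|ke+lf|^2=k^2(|e|^2-\gamma)+l^2(|f|^2-\gamma)+(k+l)^2\gamma$$
shows that $\pm e$ and $\pm f$ are the only shortest vectors in their classes modulo $2L$. It also shows that $e-f$ is shortest in the third nonzero class. The same reasoning applies to any other parallelogram that occurs, so its sides are, up to sign, two of $e,f,e-f$.

Choose $u$ orthogonal to no nonzero lattice vector and with $(u\cdot e,\ u\cdot f,\ u\cdot(e-f))$ close to $(8,5,3)$. Since $64/25$, $25/9$ and $64/9$ all exceed $16/7$, this $u$ is good. ∎

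The next lemma shows that data in a sector suffice. It will let us use a discontinuous field of directions on the sphere.

**Lemma 8 (sectors).** *Let $(\Gamma,u)$ be stable and let $S$ be a nonempty open sector. Let $V$ be curl-free, with spectrum in $|\xi|\le\lambda$ and $|V(x)|\le C(1+|x|)^3$. Suppose that*
$$V(\gamma)=\partial_{u_\gamma}V(\gamma)=0\qquad(\gamma\in\Gamma\cap S),$$
*where $u_\gamma\to u$ as $\operatorname{dist}(\gamma,\partial S)\to\infty$. Then $V=0$.*

*Proof.* Let $K$ be the stability constant. By dilation, choose a Schwartz function $g$ with spectrum in $|\xi|\le\lambda'-\lambda$ and with
$$g(0)=1,\qquad |g|\le1,\qquad |\nabla g|\le\frac1{8K}.$$
Choose $R$ so that $|g(x)|\le1/4$ for $|x|\ge R$.

Fix an interior direction $e$ of $S$ and any $z_0\in\mathbb R^2$. Put $z=z_0+re$ and $m=\lfloor cr\rfloor$. If $c$ is small, then as $r\to\infty$ the disc $|x-z|\le Rm$ lies in $S$, and its distance from $\partial S$ tends to infinity. Define
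$$W_k(x)=g\big((x-z)/m\big)^kV(x)\in\mathcal B,\qquad1\le k\le m.$$
Since $V$ has compact spectrum, $\nabla V$ also grows at most cubically. We have $\|W_1\|\le Cr^3$, and for $2\le k\le m$:

* $\|\operatorname{curl}W_k\|\le\|W_{k-1}\|/(8K)$.
* At points $\gamma\in\Gamma$ in the disc, $W_k=0$ and $|\partial_uW_k|=|\partial_{u-u_\gamma}W_k|\le o(1)\|W_k\|$, by Bernstein's inequality.
* Outside the disc, $|W_k|+|\nabla W_k|\le C4^{-k}r^3$.

For large $r$, stability therefore gives $\|W_k\|\le\frac14\|W_{k-1}\|+C4^{-k}r^3$. Hence
$$|V(z_0+re)|\le\|W_m\|\le Cm4^{-m}r^3.$$
Each component $f$ of $r\mapsto V(z_0+re)$ is entire of exponential type, has polynomial growth on $\mathbb R$, and decays exponentially as $r\to+\infty$. A nonzero function with the first two properties satisfies $\int|\log|f(r)||\,(1+r^2)^{-1}dr<\infty$ [Ko, Ch. III]. So $f=0$. Since $z_0$ was arbitrary, $V=0$. ∎

## 5. A sampling inequality on the sphere

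We use the standard localized kernels. Let $\alpha$ be smooth and compactly supported on $[0,\infty)$, with $\alpha=1$ near $0$. With $P_l$ the Legendre polynomials, put
$$K_n(x,y)=\sum_l\alpha(l/n)\frac{2l+1}{4\pi}P_l(x\cdot y).$$
Then for all $k$ and $m$ (see [NPW] and [DX, §2.6]),
$$|\nabla_x^kK_n(x,y)|\le C_{k,m}\,n^{2+k}(1+nd(x,y))^{-m}.\tag{9}$$
By the Mehler–Heine formula, $n^{-2}K_n$ at distance $|z|/n$ converges locally uniformly to the planar kernel with Fourier transform $\alpha(2\pi|\xi|)$.

For $P\in\Pi_{2\pi\lambda n}$, regard $V=\nabla P$ as an $\mathbb R^3$-valued polynomial of degree at most $2\pi\lambda n+1$. Its derivatives are taken componentwise. Put
$$V^*(x)=n^2\int|V(y)|\,(1+nd(x,y))^{-3}\,dy.$$
A suitable $K_n$ reproduces $V$, so (9) gives
$$|\nabla^kV(y)|\le C_kn^k(1+nd(x,y))^3\,V^*(x).\tag{10}$$
Directly from the definition, for any grid $X_n$,
$$\int V^*\le C\|V\|_1,\qquad\sum_{x\in X_n}V^*(x)\le Cn^2\|V\|_1.\tag{11}$$

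**Proposition 9.** *Let $X_n$ and $\mathcal C_n$ be as in Proposition 4. There are tangent fields $u_n$, with Cartesian components in $\Pi_{(\lambda'-\lambda)n}$ and $|\nabla^ku_n|\le C_kn^k$ for all $k\ge0$, with the following property. For large $n$, all $P\in\Pi_{2\pi\lambda n}$ and $V=\nabla P$,*
$$\sum_{x\in X_n\setminus\mathcal C_n}\Big(|V(x)|+\frac1n|\partial_{u_n}V(x)|\Big)\ge cn^2\|V\|_1.$$

*Proof.* We use the limiting coordinates of each chart. In a chart of type (L), call a tangent vector *suitable* if it is good for the lattice generated by $\nabla a$ and $\nabla b$. In a chart of type (R), call it suitable if it equals the vector $(1,\tau)$ of Lemma 6 in an orthonormal frame with second vector $\nabla b/|\nabla b|$.

By Lemma 7, finitely many closed caps cover the sphere, each lying in one chart and carrying a smooth suitable field. Let $u(x)$ be the value of the field of the first cap containing $x$. Let $E$ be the union of the boundary circles of the caps.

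Convolve the Cartesian components of $u$ with a kernel $K_n$ whose cutoff $\alpha$ is supported in $[0,(\lambda'-\lambda)/2]$. Let $u_n$ be the tangential projection of the result. It has the required degree for large $n$. By (9) it has the required derivative bounds, and
$$|u_n(x)-u(x)|\le\frac C{1+nd(x,E)}.\tag{12}$$

We claim that for every $\varepsilon>0$ there is $R$ such that, for all $n\ge R$, all $x$ and all $P$,
$$|V(x)|\le R\sum_{\substack{y\in X_n\setminus\mathcal C_n\\ d(x,y)\le R/n}}\Big(|V(y)|+\frac1n|\partial_{u_n}V(y)|\Big)+\varepsilon V^*(x).\tag{13}$$
Integrating (13) and using (11) with $\varepsilon$ small proves the proposition.

Suppose (13) fails for some $\varepsilon$. Take counterexamples with $R\to\infty$, at points $x_n$, normalized by $|V(x_n)|=1$. Then $V^*(x_n)\le1/\varepsilon$, and the sums in (13) tend to zero. Pull everything back to the plane by $z\mapsto\exp_{x_n}(z/n)$, using orthonormal frames at $x_n$. Along a subsequence, $x_n\to x_\infty$, the frames converge, and the following limits exist.

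*The field $V$.* By (10), it converges locally with all derivatives to a field $V_\infty$ of at most cubic growth, with $|V_\infty(0)|=1$. The limit is a planar curl-free field, because it is the limit of the gradients of the pullbacks of $nP$. If $\alpha=1$ on a neighbourhood of $[0,2\pi\lambda]$, then $K_n$ reproduces $V$ for large $n$. By (9), (10) and dominated convergence, $\widehat{V_\infty}=\alpha(2\pi|\xi|)\widehat{V_\infty}$ for every such $\alpha$. So the spectrum of $V_\infty$ lies in $|\xi|\le\lambda$.

*The directions.* Each of the finitely many circles in $E\cup\mathcal C_n$ converges to a line or leaves every compact set. Choose an open sector $S$ avoiding these lines. On $S$, the pullback of $u$ converges to a constant $u_\infty$, which is suitable at $x_\infty$ for some chart $U$. The pullbacks of $u_n$ converge locally uniformly to a field $\tilde u$. By (12),
$$|\tilde u(z)-u_\infty|\le \frac{C}{1+\operatorname{dist}(z,\partial S)}\qquad(z\in S).$$

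*The points.* Use the chart $U$ to describe $X_n$. If $U$ is of type (L), the pullbacks converge to a translate $\Gamma$ of the lattice dual to $\mathbb Z\nabla a+\mathbb Z\nabla b$ at $x_\infty$. If $U$ is of type (R), each $s_j$ varies by $O(1/n)$ on bounded sets of $z$. A diagonal subsequence then converges to a set $\Gamma$ as in Lemma 6, with $h=|\nabla b(x_\infty)|$. In both cases $(\Gamma,u_\infty)$ is stable.

Since the sums in (13) tend to zero, $V_\infty(\gamma)=\partial_{\tilde u(\gamma)}V_\infty(\gamma)=0$ for all $\gamma\in\Gamma\cap S$. Lemma 8 gives $V_\infty=0$, contradicting $|V_\infty(0)|=1$. ∎

## 6. Proof of Theorem 1

Put $t=\lfloor2\pi\lambda n\rfloor$. Let $X^+=X_n$ be the grid of Proposition 4. Proposition 5 with $f=1$ gives $|X^+|=4\pi n^2+O(1)=N/2+O(1)$. So there is a grid $X^-$, agreeing with $X^+$ off $\mathcal C_n$, with
$$|X^+|+|X^-|=N.$$

For $0<\delta\le1$, put
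$$v=\frac\delta n u_n,\qquad w_\pm=\pm v+\tfrac12(\operatorname{div}v)\,v.$$
Then $|\nabla^kv|\le C_k\delta n^{k-1}$ and $|\nabla^k(w_\pm\mp v)|\le C_k\delta^2n^{k-1}$. Let $\Phi_\pm$ be the time-one flow of $w_\pm$. Let $Y$ be the list of the $N$ points $\Phi_\pm(x)$, $x\in X^\pm$.

Fix $P\in\Pi_t^0$ with $\|\nabla P\|_1=1$, and put $V=\nabla P$. All constants below are independent of $\delta$.

*The initial error.* We have $(\operatorname{div}v)\,\partial_vP+\partial_v(\partial_vP)=\operatorname{div}((\partial_vP)v)$. Taylor's formula along the flow, together with (10), therefore gives
$$P(\Phi_\pm x)=f_\pm(x)+O(\delta^3/n)\,V^*(x),\qquad f_\pm=P\pm\partial_vP+\tfrac12\operatorname{div}\big((\partial_vP)v\big).$$
For large $n$, the $f_\pm$ are polynomials of degree at most $t+2(\lambda'-\lambda)n+2\le2\pi\lambda'n$. Their sum has integral zero. By (10), (11) and the Poincaré inequality, $\|f_\pm\|_1+\|\nabla f_\pm\|_1\le C$. Proposition 5 and (11) now give
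$$\Big|\sum_{y\in Y}P(y)\Big|\le C(1+\delta^3n).\tag{14}$$

*The sampled gradient.* For $x\in X^+\setminus\mathcal C_n$, both $\Phi_+x$ and $\Phi_-x$ are in $Y$, and
$$V(\Phi_\pm x)=V(x)\pm\partial_vV(x)+O(\delta^2)\,V^*(x).$$
Hence
$$|V(\Phi_+x)|+|V(\Phi_-x)|\ge\delta\Big(|V(x)|+\frac1n|\partial_{u_n}V(x)|\Big)-C\delta^2V^*(x).$$
By Proposition 9 and (11), for all sufficiently small $\delta$,
$$\sum_{y\in Y}|\nabla P(y)|\ge c_1\delta n^2.\tag{15}$$

*The correction.* Let $0<s\le1$. Move each $y\in Y$ for time $s/n$ along the field
$$\frac{\nabla P}{\sqrt{|\nabla P|^2+s^2}},$$
and call the endpoint $y(P)$. The speed is at most $1$, and $P$ increases at rate at least $|\nabla P|-s$. By (10), $|\nabla P|$ changes by at most $CsV^*(x)$ along the trajectory starting at $\Phi_\pm x$. Using (11), (14) and (15),
$$\sum_{y\in Y}P(y(P))\ge\frac sn\,(c_1\delta-C_1s)\,n^2-C(1+\delta^3n).$$
Take $s=c_1\delta/(2C_1)$. The right side becomes $c_2\delta^2n-C(1+\delta^3n)$ with $c_2>0$. It is positive if we first fix $\delta$ small and then take $n$ large.

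The unit sphere of $\Pi_t^0$ is compact, so positivity survives a sufficiently small perturbation of $Y$. We may thus assume that the $N$ starting points are distinct. The endpoints $y(P)$ are defined and continuous for all $P\in\Pi_t^0$. They are distinct, because each flow is a diffeomorphism. Lemma 3 gives a $t$-design with exactly $N$ points. ∎

## 7. Proof of Theorem 2

This section is independent of Sections 2–6. We use three classical facts about real trigonometric polynomials $T$ of degree at most $D$ (see [Z, Ch. X] and [BE, §5.1]).

* Bernstein's inequality: $\int|T'|\le D\int|T|$ over a period.
* M. Riesz's formula: $T'(0)=\sum_kc_kT(\alpha_k)$, for fixed $c_k,\alpha_k$ with $\sum|c_k|=D$.
* M. Riesz's lemma: if $T(s_0)=\max|T|$, then $T(s)\ge T(s_0)\cos D(s-s_0)$ for $|s-s_0|\le\pi/(2D)$.

Put $D=t+1$ and $h=\pi/(2D)$. Let $\Omega$ be the union of the circles $\theta=jh$, $0<j<2D$, and the pole-to-pole meridian $\varphi=0$. For nonzero $P\in\Pi_t^0$, put
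$$M=\max_\Omega P,\qquad F=M-P,\qquad I=\frac1{4\pi}\int|F|.$$
Then $F\ge0$ on $\Omega$, and $F$ has mean $M$. We bound the total variation of $P$ on $\Omega$ in terms of $M$.

*Step 1: comparing $I$ and $M$.* For fixed $\varphi$, the function $G=F\sin\theta$ is a trigonometric polynomial in $\theta$ of degree at most $D$. It is nonnegative at the points $jh\in[0,\pi]$, and $G'(0)\ge0\ge G'(\pi)$. The error formula for linear interpolation gives
$$\int_0^\pi G_-\le\frac{h^2}8\int_0^\pi(G'')_+\le\frac{h^2}{16}\int_0^\pi|G''|,$$
where the subscripts denote negative and positive parts. Add the inequalities for opposite meridians, apply Bernstein's inequality twice, and integrate in $\varphi$. This gives $\int F_-\le\frac{\pi^2}{64}\int|F|$, and hence
$$(1-\pi^2/32)\,I\le M.\tag{16}$$

*Step 2: the eastward derivative.* Let $e(x)$ be the eastward unit vector, and put $E_\alpha(x)=x\cos\alpha+e(x)\sin\alpha$. Riesz's formula for $\alpha\mapsto F(E_\alpha x)\cos\alpha$ gives
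$$|\partial_eF(x)|\le\sum_k|c_k|\,|\cos\alpha_k|\,|F(E_{\alpha_k}x)|.$$
The map $E_\alpha$ commutes with rotations about the polar axis and multiplies height by $\cos\alpha$. If $\cos\alpha\ne0$, it is therefore injective with area Jacobian $|\cos\alpha|$. Consequently
$$\iint|\partial_\varphi F|\,d\theta\,d\varphi=\int|\partial_eF|\le4\pi DI.\tag{17}$$

*Step 3: the circles.* For $T$ of degree at most $D$, put $S(s)=\sum_{j=0}^{4D-1}|T(s+jh)|$, and let $s_0$ maximize $S$. Apply Riesz's lemma to $\sum_j\pm T(s+jh)$, with signs chosen so that its value at $s_0$ is $S(s_0)$. This gives
$$\int_0^{2\pi}|T|=\int_{s_0-h/2}^{s_0+h/2}S\ge\frac{\sqrt2}D\,S(s_0)\ge\frac{\sqrt2}D\,S(0).$$
Take $T=\partial_\varphi F$ as a function of $\theta\in[0,2\pi]$, and integrate over $0\le\varphi<\pi$. By (17), the total variation of $F$ on the circles is at most $2\sqrt2\,\pi D^2I$.

*Step 4: the meridian.* For $T$ of degree at most $D$, each of the expressions $T(\pi/2)\pm T(-\pi/2)$ involves at most $D+1$ Fourier coefficients, each with a factor of modulus $2$. So
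$$|T(\pi/2)|+|T(-\pi/2)|\le\frac{D+1}\pi\int_0^{2\pi}|T|.$$
Apply this to $F\sin\theta$ in coordinates having a given great circle as equator, and integrate over $0\le\varphi<\pi$. The integral of $|F|$ over any great circle is then at most $4(D+1)I$. By Bernstein's inequality, the variation of $F$ on the meridian is at most $4(D-1)(D+1)I\le4D^2I$.

Combining Steps 3 and 4 with (16), for $N\ge10D^2$ we obtain
$$\operatorname{Var}_\Omega P\le\frac{2\sqrt2\,\pi+4}{1-\pi^2/32}\,D^2M<19D^2M<2N\max_\Omega P.\tag{18}$$

*Step 5: choosing the points.* Delete the longitudes $-\varepsilon<\varphi<0$ from each circle. Join the remaining arcs, and the two poles, by meridian segments lying alternately on $\varphi=0$ and $\varphi=-\varepsilon$. This gives a simple piecewise smooth arc $\gamma:[0,1]\to S^2$.

As $\varepsilon\to0$, the maximum and the variation of $P$ on $\gamma$ converge to those on $\Omega$, uniformly on the unit sphere of $\Pi_t^0$. By (18) and compactness, we can fix $\varepsilon$ and $c>0$ so that on this unit sphere
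$$\max_\gamma P-\frac1{2N}\operatorname{Var}_\gamma P\ge c.$$

Let $\mu_P$ be the probability measure on $[0,1]$ with density proportional to $e^{KP(\gamma(s))}$. Let $y_i(P)$ be the image under $\gamma$ of its $(i-\frac12)/N$ quantile. These $N$ points are distinct and depend continuously on $P\in\Pi_t^0$. The empirical distribution function of the quantiles differs from that of $\mu_P$ by at most $1/(2N)$. Integration by parts gives
$$\frac1N\sum_iP(y_i(P))\ge\int P\circ\gamma\,d\mu_P-\frac1{2N}\operatorname{Var}_\gamma P.$$
As $K\to\infty$, the integral tends to $\max_\gamma P$ uniformly on the unit sphere. For large $K$ the right side is therefore positive there, and Lemma 3 completes the proof. ∎
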